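\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{rem}[teo]{Remark}
\newtheorem{que}[teo]{Question}

\newcommand{\proofof}[1]{\par\smallskip\noindent{\it Proof of}\ \ref{#1}.\ }
\newcommand{\qedof}[1]{\hfill\fbox{\ref{#1}}\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\title{Contact Structures Transverse to a Reeb Field,\\
Reeb Combings, and Pseudo-Legendrian Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent{\small{\sc Abstract}. We prove that on a closed oriented 3-manifold every
positive contact structure transverse to the Reeb field of a positive contact
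form $\lambda$ is isotopic to $\ker\lambda$, and that the space of all such
structures is weakly contractible. No closeness, tightness or dynamical
hypothesis is needed. We deduce that: (1) the isotopy class of a contact
structure is a $C^0$-locally constant function of its Reeb field, and likewise in
the presence of a Legendrian link; (2) the space of contact structures has the same
weak homotopy type in the $C^0$ and in the $C^\infty$ topology, and this type does
not change if one adds the $C^2$ foliations without invariant transverse measure;
(3) a convex boundary of a symplectic 4-manifold dominates only one contact
structure up to isotopy. The proof shows that the obstruction to interpolating
between the two structures is carried by finitely many attracting closed orbits
of their line field of intersection, and then removes it.}

\section*{Introduction}

This paper determines how much of a contact structure on a closed oriented
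3-manifold $M$ is remembered by a Reeb field that is known only roughly. Contact
structures will be cooriented and positive throughout. The problem has three
forms:
\begin{enumerate}
\item {\em Fixed field}: describe the contact structures transverse to a given
nowhere-zero vector field $v$;
\item {\em Variable field}: decide which homotopies of $v$ force an isotopy of
the contact structure;
\item {\em Fields and links}: do the same for pairs $(v,L)$, where $L$ is a
Legendrian link, and hence is transverse to $v$.
\end{enumerate}

Benedetti and Petronio~\cite{BP,lnm} gave combinatorial presentations of fields
up to homotopy ({\em combings}) and of pairs $(v,L)$, with $L$ transverse to $v$,
up to homotopy through such pairs ({\em pseudo-Legendrian links}). They asked how
far these objects are from contact structures and Legendrian links, and how the
theory with a fixed field compares with the theory with a variable one. An
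arbitrary homotopy of the field loses much information. Every combing is
represented by an overtwisted structure~\cite{El}, so a combing cannot see
tightness. Chernov~\cite{Ch} proved that the finite-order invariants of Legendrian
knots are just those of knots transverse to $v$, and Vogel~\cite{Vo2} showed
that even loose Legendrian unknots carry information beyond the formal data. Our
main result says that for a Reeb field the mere condition of transversality loses
nothing.

\begin{teo}\label{main}
Let $\lambda$ be a positive contact form on a closed oriented $3$-manifold, with
Reeb field $R$. Every positive contact structure positively transverse to $R$ is
isotopic to $\ker\lambda$, through contact structures transverse to $R$. More
strongly, the space of these structures is weakly contractible.
\end{teo}

If the second structure is $\ker\alpha$, the hypothesis is the single inequality
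$\alpha(R)>0$. When the Reeb field of $\alpha$ is also positively transverse to
$\ker\lambda$, the segment from $\lambda$ to $\alpha$ consists of contact forms,
and the isotopy is classical. With one inequality only, the segment may pass
through negative contact forms (Remark~\ref{example}).

The closest earlier result is Colin's theorem~\cite{Co}: a contact structure on a
closed 3-manifold has a $C^0$-neighbourhood in which all contact structures are
isotopic. Theorem~\ref{main} replaces this small neighbourhood by the whole open
half-space determined by any Reeb field, and it treats families of every
dimension. Structures transverse to circle and Seifert fibrations were studied
with convex surfaces by Giroux~\cite{Gi} and Massot~\cite{Ma}. That a Reeb flow
determines its contact structure from coarse data was known for some special
flows: Anosov flows~\cite{BM}, and flows carried by a positive
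flow-spine~\cite{IIKN}. As far as we know, even the connectedness assertion of
Theorem~\ref{main} is new for general Reeb flows. So is the consequence that a
tight structure is never transverse to the Reeb field of an overtwisted one, nor
conversely.

The main applications are the following.
\begin{itemize}
\item[(a)] Two contact structures are isotopic if and only if their Reeb fields
are homotopic through Reeb fields. The homotopy need only be continuous, and
nothing is assumed on how the contact forms vary along it. The same holds with
links, so the Legendrian classification of pairs $(\xi,L)$ is the
pseudo-Legendrian one restricted to Reeb fields (Theorem~\ref{pairs}).
\item[(b)] The space of contact structures with the $C^\infty$ topology is weakly
homotopy equivalent to the space consisting of the contact structures and the
$C^2$ foliations without invariant transverse measure, with the $C^0$ topology
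(Theorem~\ref{czero}). On path components this is Colin's theorem together with,
for these foliations, Vogel's uniqueness theorem for contact
approximations~\cite{Vo1}. We obtain both in all degrees. For foliations we rely
on a theorem of Zung~\cite{Zu}.
\item[(c)] If the boundary of a symplectic 4-manifold is both convex and strictly
pseudoconvex for a tame almost complex structure, then the two resulting contact
structures are isotopic (Corollary~\ref{filling}).
\end{itemize}

The proof of Theorem~\ref{main} is self-contained, and it uses neither convex
surfaces nor holomorphic curves. We study the vector field $Z$ along which the two
plane fields meet, and the action of its flow on the planes containing $Z$. This
point of view comes from the theory of pairs of contact structures of
{\em opposite} signs, due to Mitsumatsu~\cite{Mi} and
Eliashberg--Thurston~\cite{ET} and developed in~\cite{CF,Mas}. For structures of
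the same sign, one can interpolate unless some plane is trapped between them
forever. The key observation is that transversality to a Reeb field forces the
flow of $Z$ to contract {\em all} normal directions along a trapped orbit. So there
are only finitely many such orbits, and they are closed and attracting. A
$C^0$-small deformation then turns each of them from a node into a focus, which
traps nothing.

\section{Transverse planes and Legendrian fields}\label{setup}

This section fixes the notation and translates the problem into one about a
single vector field.

\paragraph{Manifolds and fields}
Throughout, $M$ is a closed oriented 3-manifold. A {\em Reeb field} of a contact
structure $\xi$ is a positive multiple of the Reeb vector field of a form defining
$\xi$ with its coorientation. `Transverse' means positively transverse whenever a
vector field and a cooriented plane field are involved. We write $\cC$ for the
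space of contact structures with the $C^\infty$ topology. By Gray's
theorem~\cite{Ge}, a smooth path in $\cC$ is induced by an isotopy of $M$. If a
link is Legendrian at all times, the isotopy can be taken to preserve it.

In this section and the next we fix a contact form $\lambda$, with kernel $\xi$,
Reeb vector field $R$, and volume form $\mu=\lambda\wedge d\lambda$. Contracting
the zero 4-form $\lambda\wedge\gamma\wedge d\lambda$ gives the identity
\begin{equation}\label{identity}
\lambda\wedge\gamma\wedge\iota_Yd\lambda=\gamma(Y)\,\mu
\end{equation}
for every 1-form $\gamma$ and every vector field $Y$ tangent to $\xi$.

\paragraph{The field of intersection}
A plane field transverse to $R$ is the kernel of a unique form $\lambda+\beta$
with $\beta(R)=0$. In turn $\beta=\iota_Zd\lambda$ for a unique section $Z$ of
$\xi$. We thus identify the plane fields transverse to $R$ with the sections of
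$\xi$. The two plane fields coincide where $Z$ vanishes, and elsewhere they meet
along $Z$. Given $Z$, define functions $D$ and $B$ on $M$, and $Q$ on $M\times\R$, by
$$
\lambda\wedge d\beta=D\mu,\qquad \beta\wedge d\beta=B\mu,\qquad
Q(x,w)=1+D(x)\,w+B(x)\,w^2 .
$$

\begin{lem}\label{formulas}
\begin{itemize}
\item[(i)] For every function $w$ on $M$,
$$(\lambda+w\beta)\wedge d(\lambda+w\beta)=\big(Z(w)+Q(\cdot,w)\big)\,\mu .$$
\item[(ii)] Where $Z\neq0$, the functions $y=\lambda$ and $z=\beta$ are linear
coordinates on $TM/\R Z$. In these coordinates the linearized flow of $Z$ is
\begin{equation}\label{linear}
\dot y=z,\qquad \dot z=-By+Dz .
\end{equation}
\end{itemize}
\end{lem}

\proofof{formulas}
The 3-form $\beta\wedge d\lambda$ vanishes, since its contraction with $R$ does.
By~(\ref{identity}) we have $\lambda\wedge dw\wedge\beta=Z(w)\mu$. Expanding the
product gives (i).

For (ii), note that $\lambda(Z)=\beta(Z)=0$ and $\iota_Z\mu=-\lambda\wedge\beta$.
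So $\lambda$ and $\beta$ form a basis of the annihilator of $Z$. Cartan's formula
gives $L_Z\lambda=\beta$ and $L_Z\beta=\iota_Zd\beta$. The last form annihilates
$Z$, so it equals $a_1\lambda+a_2\beta$ for some functions $a_1,a_2$. Contracting
the definitions of $D$ and $B$ with $Z$ gives $a_2=D$ and $a_1=-B$.
\qedof{formulas}

We call $Z$ {\em admissible} if $1+D+B>0$. By (i), this means exactly that the
corresponding plane field is a positive contact structure.

\paragraph{The Riccati flow}
For admissible $Z$ we consider the vector field
$$\widetilde Z=Z-Q\,\partial_w$$
on the strip $M\times[0,1]$. It describes the evolution of the planes
$\ker(\lambda+w\beta)$ under the flow of $Z$. Since $Q>0$ at $w=0$ and at $w=1$,
orbits can enter the strip only at $w=1$ and leave it only at $w=0$. A point
$x\in M$ is {\em trapped} if some orbit of $\widetilde Z$ through a point $(x,w)$
stays in the strip for all times $t\in\R$. The trapped points form a compact
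$Z$-invariant set $\Lambda(Z)$. If an orbit stays in the strip for all positive
times, or for all negative times, then its limit set shows that
$\Lambda(Z)\neq\emptyset$.

\begin{rem}\label{example}
{\em On $S^1\times\R^2$ with coordinates $(x_1,x_2,x_3)$, take
$\lambda=dx_3-x_2\,dx_1$ and
$Z=\partial_1+x_2\,\partial_3-(5x_2+6x_3)\,\partial_2$. Then
$Q=(1-2w)(1-3w)$, so $Z$ is admissible. But $\lambda+w\beta$ is a negative contact
form for constant $w\in(\frac13,\frac12)$, and the closed orbit $x_2=x_3=0$ is
trapped.}
\end{rem}

\section{A contraction of the space\\ of transverse contact structures}\label{contraction}

\paragraph{Definitions and statement}
We prove a relative and controlled form of Theorem~\ref{main}. Let $A\subset M$ be
a closed set and let $L$ be a $\xi$-Legendrian link; either may be empty. Let $\cO$
be an open subset of the total space of $\xi$ which contains the zero section and
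has convex fibres. Denote by $\cT$ the space of admissible fields which take values
in $\cO$, vanish on $A$, and are tangent to $L$, with the $C^\infty$ topology. The
last two conditions say that the corresponding contact structure agrees with $\xi$
on $A$ and has $L$ as a Legendrian link.

\begin{teo}\label{precise}
The space $\cT$ is weakly contractible.
\end{teo}

Theorem~\ref{main} is the case $\cO=\xi$, $A=L=\emptyset$. The space $\cT$ is open
in a linear space of sections, so every continuous map from a sphere to $\cT$ is
homotopic to a smooth family. We therefore fix a smooth family
$(Z_\sigma)_{\sigma\in P}$ in $\cT$, where $P$ is a sphere, and we must deform it to
the constant family $0$. This is easy when there are no trapped points, so we begin
with that case. We then describe the trapped points, and finally we remove them.

\paragraph{Fields without trapped points}

\begin{lem}\label{untrapped}
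If $\Lambda(Z_\sigma)=\emptyset$ for all $\sigma$, the family $(Z_\sigma)$ is
homotopic in $\cT$ to the constant family $0$.
\end{lem}

\proofof{untrapped}
We omit $\sigma$; everything below depends smoothly on it. The orbit of
$\widetilde Z$ through a point of the strip reaches $w=0$ after a time
$\tau_0\geq0$, and it came from $w=1$ a time $\tau_1\geq0$ earlier. Both are smooth
functions, because $\widetilde Z$ is transverse to the boundary. The flow of
$\widetilde Z$ sends vertical segments to vertical segments and preserves their
orientation. Since $Q>0$ on the boundary, this gives $\partial_w\tau_0>0$ and
$\partial_w\tau_1<0$. So the function $u=\tau_0/(\tau_0+\tau_1)$ satisfies
$$u|_{w=0}=0,\qquad u|_{w=1}=1,\qquad \partial_wu>0,\qquad
\widetilde Z(u)=-\frac1{\tau_0+\tau_1}<0 .$$
For $t\in[0,1]$ the level set $\{u=t\}$ is thus the graph of a smooth function
$w_t:M\to[0,1]$, with $w_0=0$ and $w_1=1$. Differentiating $u(x,w_t(x))=t$ along
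$Z$, we find on this graph
$$\widetilde Z(u)=-\partial_wu\cdot\big(Z(w_t)+Q(\cdot,w_t)\big).$$
Hence $Z(w_t)+Q(\cdot,w_t)>0$, and $w_tZ$ is admissible by
Lemma~\ref{formulas}(i). It lies in $\cT$ because $\cO$ has convex fibres.
\qedof{untrapped}

\paragraph{Trapped orbits attract}
We state the next lemma abstractly, because we will also apply it with modified
coefficients. The definition of a trapped point makes sense for any flow on a
compact space and any continuous functions $D,B$ with $1+D+B>0$, using the equation
$\dot w=-Q$ along the orbits.

\begin{lem}\label{decay}
Consider a flow on a compact space $X$ and continuous functions $D,B$ on $X$ with
$1+D+B>0$. Assume that every point of $X$ is trapped. Then there is a constant $C$
such that every solution of~{\rm(\ref{linear})} along an orbit satisfies
$$|(y,z)(t)|\leq Ce^{-t}\,|(y,z)(0)|\qquad\hbox{for all }t\geq0 .$$
\end{lem}

\proofof{decay}
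Choose $c\in(0,\frac12)$ such that $Q>0$ on $X\times([0,c]\cup[1-c,1])$. A solution
of $\dot w=-Q$ which stays in $[0,1]$ for all $t\geq0$ never enters $[0,c]$, since
otherwise it would reach $0$ and leave. Similarly, a solution which stays in $[0,1]$
for all $t\in\R$ takes its values in $[c,1-c]$.

Let $w(t)\in[c,1]$ be a solution defined for all $t\geq0$. Define $z$ by
$\dot z=(D+Bw)z$ and $z(0)=1$, and put $y=-wz$. Then $(y,z)$
solves~(\ref{linear}). Moreover $\dot y=z=-y/w$, and $1/w\geq1$. Therefore
$$|y(t)|\leq e^{-t},\qquad |z(t)|\leq e^{-t}/c .$$

Over any point of $X$ there are two such solutions $w$. One is a solution $w_*$
which stays in $[c,1-c]$ for all time. The other is the solution $w^*$ with
$w^*(0)=1$: for $t>0$ it stays below $1$, and it cannot cross $w_*$. The initial
vectors $(-w_*(0),1)$ and $(-1,1)$ have bounded length and determinant at least $c$.
The estimate for all solutions follows by linearity.
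\qedof{decay}

A {\em sink} of $Z$ will mean a non-constant closed orbit which is hyperbolic and
attracting.

\begin{prop}\label{sinks}
If $Z$ is admissible, then $\Lambda(Z)$ is a union of finitely many sinks.
\end{prop}

\proofof{sinks}
At a zero $x$ of $Z$ we have $\beta=0$, hence $B=0$. Then $Q(x,\cdot)$ is affine and
positive at $0$ and $1$, so it is positive on $[0,1]$, and $x$ is not trapped. Thus
$\Lambda=\Lambda(Z)$ is a compact invariant set without zeros. By
Lemmas~\ref{formulas}(ii) and~\ref{decay}, the linearized flow contracts $TM/\R Z$
uniformly over $\Lambda$.

The rest of the argument is classical. Let $\phi_t$ be the flow of $Z$, and choose
$T>0$ such that the linearized flow contracts by a factor $4$ in time $T$ over
$\Lambda$. For $x\in\Lambda$ let $N_x$ be the disc of radius $r$ centred at $x$ and
orthogonal to $Z$. If $r$ is small, then by compactness the flow induces, for every
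$x\in\Lambda$, a map $N_x\to N_{\phi_T(x)}$ which preserves centres and is
$\frac12$-Lipschitz.

Take $x\in\Lambda$ and a recurrent point $p$ in its $\alpha$-limit set. Following
the orbit of $p$ until a sufficiently late and close return, we obtain a
contraction of $N_p$ into itself. Its fixed point lies on a sink $K$ whose basin
contains $p$. The backward orbit of $x$ therefore returns at arbitrarily large times
to a compact subset of this basin. Compact subsets of the basin are attracted to $K$
uniformly, so $x\in K$. Hence $\Lambda$ is a union of sinks. Each of them has a
neighbourhood which meets no other sink, so there are finitely many.
\qedof{sinks}

\paragraph{Removing the trapped orbits}

\begin{prop}\label{removal}
The family $(Z_\sigma)$ is homotopic in $\cT$ to a smooth family $(Z'_\sigma)$ with
$\Lambda(Z'_\sigma)=\emptyset$ for all $\sigma$.
\end{prop}

\proofof{removal}
We will increase the coefficient $B$ along each trapped sink, by enough to release
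the trapped planes but not enough to destroy the attraction.

Let $\cK$ be the set of pairs $(\sigma,K)$ such that $K$ is a sink of $Z_\sigma$.
Sinks persist uniquely under perturbation, so $\cK$ is a Hausdorff manifold and
$\cK\to P$ is a local diffeomorphism. Let $\cK_0\subset\cK$ consist of the pairs with
$K$ trapped.

We claim that $\cK_0$ is compact. Take a sequence $(\sigma_n,K_n)$ in $\cK_0$ and
points $x_n\in K_n$, and assume that $(\sigma_n,x_n)\to(\sigma,x)$. Being trapped is a
closed condition, so by Proposition~\ref{sinks} the point $x$ lies on a trapped sink
$K$ of $Z_\sigma$. For large $n$ the point $x_n$ lies in the basin of the continuation
of $K$. So $K_n$ is this continuation, and the claim follows.

\smallskip
{\sc Step I}. {\em The amount of the increase.} For $(\sigma,K)\in\cK$ and $j\geq0$,
let $S_j$ be the periodic linear system~(\ref{linear}) along $K$ with $B$ replaced by
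$B+j$. Its Riccati equation is $\dot w=-(Q+jw^2)$. We say that $S_j$ is trapped if
this equation has a solution staying in $[0,1]$ for all time. We say that $S_j$ is
contracting if both its Floquet multipliers have modulus less than $1$. Put
$$I(\sigma,K)=\{\,j\geq0:\ S_j\hbox{ is not trapped, and }S_i\hbox{ is contracting
for all }i\in[0,j]\,\}.$$

Suppose that $S_j$ is trapped and $0\leq i<j$. By comparison, the solution of the
Riccati equation of $S_i$ starting at $w=1$ stays above a trapped solution for $S_j$
at all positive times. It also stays below $1$, so $S_i$ is trapped. For large $j$ we
have $Q+jw^2>0$ on $K\times[0,1]$, so $S_j$ is not trapped. Hence the set of $j$ for
which $S_j$ is trapped is either empty or a compact interval $[0,j_0]$. It follows
that $I(\sigma,K)$ is an interval.

This interval is non-empty. If $(\sigma,K)\notin\cK_0$ it contains $0$. Otherwise
$S_i$ is contracting for all $i\in[0,j_0]$ by Lemma~\ref{decay}. Contraction is an
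open condition, so $I(\sigma,K)$ contains every $j$ slightly larger than $j_0$.

For fixed $j$, the condition $j\in I(\sigma,K)$ is open in $(\sigma,K)$. A partition of
unity near the compact set $\cK_0$ therefore gives a smooth function
$k:\cK\to[0,\infty)$ with compact support such that
$$k(\sigma,K)\in I(\sigma,K)\qquad\hbox{for all }(\sigma,K)\in\cK .$$
In particular $k>0$ on $\cK_0$.

\smallskip
{\sc Step II}. {\em The linear models.} Fix a Riemannian metric and a pair
$(\sigma,K)$ in the support of $k$, and write $Z=Z_\sigma$. Use the tubular coordinates
$\exp_p(v)$ near $K$, where $p\in K$ and $v\perp T_pK$. Put $\rho=|v|$ and
$f=\lambda_p(v)$. Then $f=0$ and $df=\lambda$ along $K$. Let $Y$ be the shortest vector
field near $K$ which is tangent to $\xi$ and satisfies $\beta(Y)=-1$. These choices
depend smoothly on $(\sigma,K)$. For a constant $j\in[0,k(\sigma,K)]$ set
$$Z_j=Z+jfY .$$
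This field is tangent to $\xi$ and agrees with $Z$ on $K$. The corresponding form
$\beta_j$ satisfies, at the points of $K$,
$$\beta_j=\beta,\qquad d\beta_j=d\beta+j\,\lambda\wedge\iota_Yd\lambda .$$
By~(\ref{identity}), the coefficients of $Z_j$ along $K$ are $D$ and
$B-j\beta(Y)=B+j$. So the linearized flow of $Z_j$ along $K$ is $S_j$, which is
contracting.

Let $\Phi^t_j$ denote this linearized flow on the normal bundle of $K$, and define near
$K$
$$V_j\big(\exp_p(v)\big)=\int_0^\infty|\Phi_j^t(v)|^2\,dt .$$
This function is a positive definite quadratic form in $v$, and it depends smoothly on
all the data. The pairs $(\sigma,K)$ and the numbers $j$ range over a compact set, so
there is a constant $C$ such that, uniformly,
\begin{equation}\label{lyap}
C^{-1}\rho^2\leq V_j\leq C\rho^2,\qquad
\partial_jV_j=O(\rho^2),\qquad Z_j(V_j)=-\rho^2+O(\rho^3).
\end{equation}

\smallskip
{\sc Step III}. {\em The deformation.} We choose small positive numbers $\eps$, $r_0$
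and $r$, with $Cr^2<C^{-1}r_0^2$. We also choose a smooth function
$\chi:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and supported in $[0,r)$, such that
$|\rho\,\chi'(\rho)|\leq\eps$. Such a function exists for all $\eps$ and $r$, because
$\int_0^r d\rho/\rho$ diverges.

By compactness of the support of $k$, if $r_0$ is small then for each $\sigma$ the tubes
$\{\rho\leq r_0\}$ around the finitely many $K$ with $(\sigma,K)\in{\rm supp}\,k$ are
embedded and pairwise disjoint. For $s\in[0,1]$ define
$$Z^s_\sigma=Z_\sigma+j(\rho)\,fY,\qquad j(\rho)=s\,k(\sigma,K)\,\chi(\rho),$$
on these tubes, and $Z^s_\sigma=Z_\sigma$ elsewhere. This is a smooth family in
$(\sigma,s)$. We check two properties.

{\em The fields $Z^s_\sigma$ are admissible.} The function $1+D+B$ depends only on the
1-jet of the field. We have $f=O(\rho)$ and $\rho\,j'(\rho)=O(\eps)$. So at a point
$\exp_p(v)$ with $\rho\leq r$, the 1-jet of $Z^s_\sigma$ differs by $O(\eps+r)$ from the
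1-jet at $p$ of the model $Z_j$, where $j$ is the constant $j(\rho)$. By Step~II, the
value of $1+D+B$ for $Z^s_\sigma$ at this point is
$$(1+D+B)(p)+j(\rho)+O(\eps+r).$$
The first term has a positive lower bound and $j(\rho)\geq0$. So the value is positive
if $\eps$ and $r$ are small.

{\em Every orbit of $Z^s_\sigma$ which meets the tube $\{\rho\leq r\}$ around $K$
converges to $K$.} Let $V=V_{j(\rho)}$. Since $K$ is invariant we have
$Z^s_\sigma(\rho)=O(\rho)$, and so $Z^s_\sigma(j(\rho))=O(\eps)$. Together
with~(\ref{lyap}) this gives
$$Z^s_\sigma(V)=-\rho^2+O(\rho^3)+O(\eps\rho^2)\leq-\tfrac12\rho^2
\qquad\hbox{for }\rho\leq r_0,$$
provided that $\eps$ and $r_0$ are small. On $\{\rho\leq r\}$ we have
$V\leq Cr^2<C^{-1}r_0^2$. So an orbit starting there never reaches $\rho=r_0$, and $V$
tends to $0$ along it.

The second property for $s=0$ shows that the tube $\{\rho\leq r\}$ lies in the basin of
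$K$ for $Z_\sigma$. It therefore contains no zero of $Z_\sigma$, so it misses $A$. The
link $L$ is invariant under $Z_\sigma$. If it meets the tube, then $K$ is a component of
$L$, and $L$ meets the tube only along $K$, where $f=0$. Finally
$|Z^s_\sigma-Z_\sigma|=O(r)$, so $Z^s_\sigma$ takes values in $\cO$ when $r$ is small. Thus
$Z^s_\sigma\in\cT$ for all $\sigma$ and $s$.

\smallskip
{\sc Step IV}. {\em The field $Z'_\sigma=Z^1_\sigma$ has no trapped points.} Otherwise, by
Proposition~\ref{sinks}, it has a trapped closed orbit $K'$.

Suppose that $K'$ meets the tube $\{\rho\leq r\}$ around some $K$ with
$(\sigma,K)\in{\rm supp}\,k$. Then $K'=K$ by Step~III. Since $\chi=1$ near $0$, the Riccati
equation of $Z'_\sigma$ along $K$ is that of $S_{k(\sigma,K)}$, which is not trapped by
Step~I. This is a contradiction.

So $K'$ misses all these tubes, and $Z'_\sigma=Z_\sigma$ near $K'$. But then
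$(\sigma,K')\in\cK_0\subset{\rm supp}\,k$, so $K'$ is the core of one of the tubes. This is
again a contradiction.
\qedof{removal}

\proofof{precise}
Apply Proposition~\ref{removal} and then Lemma~\ref{untrapped}. Every map from a sphere of
dimension $n\geq0$ to $\cT$ is homotopic to the constant map $0$.
\qedof{precise}

\section{Reeb combings and pseudo-Legendrian links}\label{combings}

We now let the field vary.

\paragraph{Statement}
Call $(v,L)$ a {\em Reeb pair} if $v$ is a Reeb field of some contact structure $\xi$ and
$L$ is a possibly empty $\xi$-Legendrian link. We then say that $(v,L)$ {\em comes from}
$(\xi,L)$. A Reeb pair is pseudo-Legendrian in the sense of~\cite{BP}. We give the set of
Reeb pairs the $C^0$ topology on $v$ and the $C^1$ topology on $L$, in which transversality
of $L$ and $v$ is an open condition. Two pairs $(\xi_0,L_0)$ and $(\xi_1,L_1)$ are
{\em isotopic} if a diffeomorphism isotopic to the identity carries one to the other.

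\begin{teo}\label{pairs}
If a Reeb pair $(v,L)$ comes from $(\xi,L)$, the isotopy class of $(\xi,L)$ depends only on
$(v,L)$, and it is a locally constant function of $(v,L)$. Consequently the isotopy classes
of pairs $(\xi,L)$ correspond bijectively to the path components of the space of Reeb
pairs.
\end{teo}

\proofof{pairs}
Let $(v',L')$ be a Reeb pair close to $(v,L)$, possibly equal to it, which comes from
$(\xi',L')$. The link $L'$ is a $C^1$-small section of a tubular neighbourhood of $L$. So
there is a diffeomorphism $\psi$ with $\psi(L')=L$ which is $C^1$-close and isotopic to the
identity. The field $\psi_*v'$ is $C^0$-close to $v$, hence transverse to $\xi$. It is a Reeb
field of $\psi_*\xi'$, and $L$ is Legendrian for both $\xi$ and $\psi_*\xi'$.

Apply Theorem~\ref{precise} to a contact form for $\psi_*\xi'$ whose Reeb vector field is
proportional to $\psi_*v'$. It joins $\xi$ to $\psi_*\xi'$ through contact structures for which
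$L$ is Legendrian. By Gray's theorem, $(\xi,L)$ and $(\xi',L')$ are isotopic. This proves the
first assertion.

Conversely, an isotopy of pairs gives a path of Reeb pairs, and any two Reeb fields of the
same contact structure are joined by a path of such fields. The bijection follows.
\qedof{pairs}

With $L=\emptyset$ we see, for instance, that tightness is both an open and a closed
condition on Reeb fields in the $C^0$ topology. For fixed $\xi$, the equivalence in
Theorem~\ref{pairs} is Legendrian isotopy combined with the action of
${\rm Aut}(M,\xi)\cap{\rm Diff}_0(M)$. This is the group singled out at the end of~\cite{BP}.

\paragraph{Sections and spines}
In~\cite{lnm,BP} a branched spine is built from a surface $\Sigma$ transverse to the flow, by
adding the orbit segments which run from $\partial\Sigma$ to their first return to $\Sigma$.
The spine is not affected if the flow is cut along $\Sigma$ and reglued by a diffeomorphism
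supported in the interior of $\Sigma$, although this may change the dynamics completely.
When $\partial\Sigma$ is positively transverse to the contact structure, such a regluing
cannot lead to a Reeb field of a different structure.

\begin{cor}\label{section}
Let $\Sigma$ be a compact surface transverse to the Reeb field $R$ of $\lambda$ and oriented
by $d\lambda$, with $\lambda$ positive on $\partial\Sigma$. Let $\Sigma\times[-a,a]$ be an
embedded flow box in which $R=\partial_t$. Suppose that a field $v$ satisfies $dt(v)>0$ in the
box, and equals $R$ outside a compact subset $E$ of its interior. If $v$ is a Reeb field of
$\zeta$, then $\zeta$ is isotopic to $\ker\lambda$.
\end{cor}

\proofof{section}
We use the device of Thurston and Winkelnkemper~\cite{TW}. Choose a collar of $\partial\Sigma$
which misses the projection of $E$ and on whose parallel circles $\lambda$ is positive. Let
$h:\Sigma\to[0,1]$ be equal to $1$ outside the collar and to $0$ near $\partial\Sigma$, and
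monotone in the collar parameter. Let $\kappa\geq0$ be compactly supported in $(-a,a)$ and
positive on the projection of $E$. The form $\eta=h\,\kappa\,dt$ satisfies
$$\eta\wedge d\lambda\geq0,\qquad\lambda\wedge d\eta\geq0,\qquad\eta\wedge d\eta=0 .$$
So $\lambda+N\eta$ is a contact form for all $N\geq0$, and its kernel is isotopic to
$\ker\lambda$. For large $N$ it is positive on $v$. Now apply Theorem~\ref{main} to the Reeb
field $v$.
\qedof{section}

\section{Applications and questions}\label{applications}

The first subsection concerns the topology of the space of contact structures, and the second
collects geometric consequences.

\subsection{The $C^0$ topology and foliations}

\paragraph{Regular plane fields}
Call a continuous cooriented plane field $\eta$ {\em regular} if it is a $C^0$-limit of contact
structures each of which has a Reeb field transverse to $\eta$. Every contact structure is
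regular. Zung~\cite{Zu} proved that the tangent plane field of a cooriented $C^2$ foliation
without invariant transverse measure is regular in this sense.

\begin{teo}\label{czero}
Let $\cX$ be a set of regular plane fields containing all contact structures, endowed with the
$C^0$ topology. Then the inclusion $\cC\to\cX$ is a weak homotopy equivalence.
\end{teo}

In particular the $C^0$ and $C^\infty$ topologies on the set of contact structures have the same
weak homotopy type. Taking for $\cX$ the union of the contact structures and the foliations just
mentioned, we also see that every family of such foliations, parametrized by a compact
polyhedron, determines a family of contact structures uniquely up to homotopy.

\proofof{czero}
Fix a metric, and measure $C^0$ distances by angles. Call a $C^0$-open set $U$ of plane fields a
{\em cell} if $U\cap\cC$ is non-empty and weakly contractible in the $C^\infty$ topology.

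Every regular $\eta$ lies in cells of arbitrarily small diameter. Indeed, given
$\eps\in(0,\pi/2)$, choose a contact structure $\xi$ at distance less than $\eps$ from $\eta$ with
a Reeb field $R$ transverse to $\eta$. Let $U$ consist of the plane fields transverse to $R$ and at
distance less than $\eps$ from $\eta$. At each point both conditions define convex cones of
covectors. So $U$ corresponds to a set $\cO$ as in Theorem~\ref{precise}, and it is a cell
containing $\eta$.

The rest is a standard partial realization argument. Let $g:D^n\to\cX$ be a continuous map which
restricts to a continuous map $S^{n-1}\to\cC$. We must deform $g$, relatively to $S^{n-1}$, to a
continuous map into $\cC$. By the Lebesgue number lemma:
\begin{itemize}
\item[$(*)$] for each $\eps>0$ there is $\eps'>0$ such that every set of plane fields contained in
the $\eps'$-ball around a point of $g(D^n)$ lies in a cell of diameter less than $\eps$.
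\end{itemize}
Choose a locally finite triangulation of $D^n\times(0,1]$ having $S^{n-1}\times(0,1]$ as a
subcomplex. We require that all simplices have diameter less than a small number $\delta$, and that
the diameters tend to $0$ towards $D^n\times\{0\}$.

We build a continuous map $G:D^n\times(0,1]\to\cC$. On the subcomplex put $G(x,t)=g(x)$. Send each
other vertex $(x,t)$ to a contact structure at distance less than $\delta t$ from $g(x)$. Extend $G$
over the remaining simplices $\Delta$ in order of increasing dimension. Each extension is made
inside $U\cap\cC$, where $U$ is a cell containing $G(\partial\Delta)$ whose diameter exceeds the
infimum of the diameters of such cells by less than ${\rm diam}\,\Delta$.

By $(*)$, the uniform continuity of $g$, and induction on the dimension of $\Delta$, all these cells
exist when $\delta$ is small, and ${\rm diam}\,G(\Delta)\to0$ as $\Delta$ approaches
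$D^n\times\{0\}$. Hence $G(x,0)=g(x)$ extends $G$ to a continuous map $D^n\times[0,1]\to\cX$. This
is the required homotopy.
\qedof{czero}

\subsection{Fillings, symmetries and fibrations}

\paragraph{Convex boundaries}
A symplectic form $\omega$ {\em dominates} a contact structure $\zeta$ on a hypersurface if it is
positive on $\zeta$.

\begin{cor}\label{filling}
Let $(W,\omega)$ be a symplectic $4$-manifold with closed boundary $M$, and suppose that
$\omega|_M=d\lambda$ for a positive contact form $\lambda$. Then the positive contact structures on
$M$ dominated by $\omega$ form a weakly contractible space, which contains $\ker\lambda$. In
particular, if $M$ is strictly $J$-convex for an almost complex structure $J$ tamed by $\omega$, its
field of complex tangencies is isotopic to $\ker\lambda$.
\end{cor}

\proofof{filling}
The structure $\ker\alpha$ is dominated by $\omega$ exactly when
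$\alpha\wedge d\lambda=\alpha(R)\mu$ is positive, so Theorem~\ref{main} applies. The complex
tangencies of a strictly $J$-convex boundary form a positive contact structure, and $\omega$ is
positive on complex lines.
\qedof{filling}

\paragraph{Contactomorphisms}
Up to homotopy, the equation that defines a contactomorphism can be replaced by a $C^1$-open
inequality.

\begin{cor}\label{diffeos}
Let $R$ be a Reeb field of $\xi$. Let $\mathcal D$ be the space of orientation-preserving
diffeomorphisms $\varphi$ of $M$ such that $\varphi_*R$ is transverse to $\xi$. Then the inclusion in
$\mathcal D$ of the group of coorientation-preserving contactomorphisms of $\xi$ is a weak homotopy
equivalence.
\end{cor}

\proofof{diffeos}
By Gray's theorem with parameters, $\varphi\mapsto\varphi^*\xi$ is a Serre fibration from the group
of orientation-preserving diffeomorphisms to $\cC$. Its fibre over $\xi$ is the group of
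contactomorphisms. The space $\mathcal D$ is the preimage of the set of structures transverse to $R$,
which is weakly contractible by Theorem~\ref{main}.
\qedof{diffeos}

\paragraph{Tangent structures and Seifert fibrations}
The first assertion of Theorem~\ref{main} extends to the closed half-space: a positive contact form
$\alpha$ with $\alpha(R)\geq0$ defines a structure isotopic to $\ker\lambda$. Indeed
$\alpha+\eps\lambda$ is contact for small $\eps\geq0$, and it is positive on $R$ for $\eps>0$. In
particular, if $R$ is tangent to a positive contact structure $\zeta$, then $\ker\lambda$ is isotopic
to $\zeta$ with either coorientation.

The fibres of a circle action without fixed points and with negative Euler number are the Reeb orbits
of a connection form whose curvature is an area form on the base orbifold. So the positive contact
structures transverse to such a Seifert fibration form a weakly contractible space, and all of them
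are isotopic to the invariant one.

\paragraph{The limits of the theorem}
It is not enough that the field preserves a volume. On $T^3=(\R/2\pi\mathbb Z)^3$ the field
$\partial_z$ is transverse to the kernels of
$$dz+\cos(nz)\,dx-\sin(nz)\,dy,\qquad n\geq1 .$$
Shrinking the coefficient of $dz$ to zero deforms these kernels through contact structures to the
standard tight structures on $T^3$, which are pairwise non-isotopic~\cite{Ka}.

We end with two problems which our argument does not settle. The first would extend
Theorem~\ref{czero} to the foliations of low regularity that arise from Dehn surgery.

\begin{que}
Let $\eta$ be the tangent plane field of a $C^0$ foliation with smooth leaves, and suppose that some
exact $2$-form is positive on $\eta$. Is $\eta$ regular?
\end{que}

If $R$ is transverse to $\ker\alpha$, with $\alpha$ a positive contact form, then $d(\lambda+t\alpha)$
is symplectic on $[0,\infty)\times M$. For large $T$ the part $[0,T]\times M$ is a Liouville cobordism
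from $\ker\lambda$ to a structure isotopic to $\ker\alpha$. Theorem~\ref{main} says that the two ends
of a cobordism of this special form are isotopic.

\begin{que}
Are the two ends of every Liouville cobordism structure on $[0,1]\times M$ isotopic?
\end{que}

This is closely related to the question of whether a contact 3-manifold is determined by its
symplectization, for which see~\cite{Ii} in the overtwisted case.

\end{document}
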